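# The high-frequency Helmholtz finite element system can be solved in quasi-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard finite element discretization of the Helmholtz equation in two or three dimensions, with $N$ unknowns, can be solved in $O(N\log^C N)$ arithmetic operations. The bound is uniform in the wavenumber and includes all setup. It holds when the discrete solution operator obeys the nontrapping bound and the mesh satisfies the usual condition for controlling pollution. The domain may be any Lipschitz domain, the coefficients may be piecewise Lipschitz with jumps, the mesh may be unstructured, and no volume absorption is needed. Polynomial trapping multiplies the cost by at most the excess growth of the solution operator.

## 1. Introduction

### 1.1 The problem and previous results

Multigrid solves Poisson's equation in time proportional to the number of unknowns. A long-standing goal is to match this, up to logarithms, for the Helmholtz equation as the wavenumber $k$ tends to infinity. The best previous results are as follows.

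**Two-level Schwarz methods.** Hu and Li [HL] proved $k$-independent convergence of a two-level method, assuming absorption or subdomains smaller than a wavelength. Later work [LXZZ, MASZ, FGLW, GS2, GST] gives $O(1)$ or $O(\log k)$ iterations under other hypotheses. These analyses assume that the coarse problem is solved exactly, and that problem is itself a large Helmholtz system. Graham and Spence [GS2] explicitly leave open how to solve it efficiently; see also [XYGGZ, §1].

**General solvers.** Nested dissection [LRT] costs $O(N^{3/2})$ in two dimensions and $O(N^2)$ in three. Fast matrix multiplication lowers these exponents, but not to 1. Time-domain methods [AGR] and one-level methods with wavelength-size subdomains [XYGGZ] need at least order $k$ global steps, hence order $kN$ work. The $O(N)$ cost in [ABHS] is at fixed frequency.

**Sweeping methods** [EY, St, CX, ZD, LJ] show nearly linear cost in experiments. Their $k$-explicit convergence is proved for constant coefficients without scatterers [CX, LJ]. For smooth nontrapping media, [GGGLS] proves convergence at the PDE level, with exact solves on subdomains of $k$-independent size.

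Homogeneous media also admit special methods, based on the FFT or on boundary integrals. To my knowledge, no bound $N^{1+o(1)}$ was known for the finite element system in general nontrapping media, even with smooth coefficients.

### 1.2 Results

Let $d\in\{2,3\}$, let $\Omega\subset\mathbb R^d$ be a bounded connected Lipschitz domain, and let $k\ge2$. Let $V\subset H^1(\Omega)$ consist of the functions vanishing on a given, possibly empty, part of $\partial\Omega$. Put

$$
a(u,v)=\int_\Omega\big(k^{-2}A\nabla u\cdot\nabla\bar v-nu\bar v\big)-\frac ik\int_{\partial\Omega}\beta u\bar v,
\qquad \|v\|_{1,k}^2=k^{-2}\|\nabla v\|^2+\|v\|^2 .
$$

Fix $C_0\ge1$, $\theta\in[0,\pi/2)$, $\alpha\in(0,1]$, $q\ge0$ and an integer $p\ge1$. We assume the following.

**(A1) Passive medium.** The complex symmetric matrix $A$, the complex function $n$ and the real function $\beta$ are bounded by $C_0$, and

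$$
\operatorname{Re}(e^{i\theta}A)\ge C_0^{-1},\quad \operatorname{Re}n\ge C_0^{-1},\quad \operatorname{Im}A\le0,\quad \operatorname{Im}n\ge0,\quad\beta\ge0 .
$$

**(A2) Piecewise regularity.** There is a closed set $\Sigma$ with $\partial\Omega\subset\Sigma\subset\overline\Omega$ whose $t$-neighbourhood has volume at most $C_0t$ for $0<t\le1$. On every cube in $\Omega\setminus\Sigma$, the coefficients $A$ and $n$ are $\alpha$-Hölder with constant $C_0$.

**(A3) Mesh.** $V_h\subset V$ is the Lagrange space of degree $p$, of dimension $N$, on a conforming shape-regular simplicial mesh. The largest element diameter $h$ satisfies $kh\le C_0$. Elements meeting $\Sigma$ may be curved, that is, uniformly bi-Lipschitz images of a scaled reference simplex.

**(A4) Stability.** For some $\rho$ with $1\le\rho\le C_0k^q$,

$$
\|u\|_{1,k}\le\rho k\sup_{0\ne v\in V_h}\frac{|a(u,v)|}{\|v\|_{1,k}}\qquad(u\in V_h).
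$$

These assumptions allow sound-soft, sound-hard and penetrable obstacles, corners, impedance boundaries and complex absorbing potentials. The mesh need not be quasi-uniform. The nontrapping case is $\rho=O(1)$.

**Cost model.** We count operations in exact arithmetic, with elementary functions at unit cost. The input consists of the mesh, the matrix of $a$, the Gram matrix $G$ of $\|\cdot\|_{1,k}$, the distance function to $\Sigma$, and the constants above. We also use $O(N)$ integrals of basis functions against B-splines. On straight elements each takes $O(1)$ operations. On curved elements we regard them as given, like the matrix entries.

Let $E\ge N$ bound the cost of building and applying a symmetric preconditioner uniformly spectrally equivalent to $G^{-1}$. This is a positive definite problem, and an optimal multigrid method gives $E=O(N)$.

On *every* mesh satisfying (A3), randomization gives $E=O(N\log^3N)$. Indeed, on an element of diameter $h_\tau$ the squared norm is equivalent to $k^{-2}h_\tau^{d-2}\sum|v_i-v_j|^2+h_\tau^d\sum|v_i|^2$, where $v_i$ are the nodal values. So $G$ is equivalent to a grounded graph Laplacian with $O(N)$ edges. For such a Laplacian, [KS] computes a spectrally equivalent sparse Cholesky factorization at the stated cost, with high probability. The rest of our algorithm is deterministic.

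**Theorem 1.** *Assume (A1)–(A4) and put $\Theta=k^{1-\alpha}+k(kh)^{2p}$. Let $f$ be an antilinear functional on $V_h$, and let $u_h\in V_h$ solve $a(u_h,\cdot)=f$. For $0<\varepsilon<1/2$ one can compute $\tilde u\in V_h$, depending linearly on $f$, with $\|\tilde u-u_h\|_{1,k}\le\varepsilon\|u_h\|_{1,k}$, in at most*

$$
C\,\big(E+\rho\,\Theta\,k^d\big)\,(\log k)^{C_d}\,\log(1/\varepsilon)
$$

*operations, including setup. Here $C_d$ depends only on $d$, and $C$ only on $\Omega$ and the fixed constants.*

Suppose the medium is piecewise Lipschitz ($\alpha=1$) and the mesh satisfies the usual pollution condition $k(kh)^{2p}\lesssim1$. Then $\Theta\lesssim1$. Since $N\gtrsim k^d$, the cost is $O(\rho N\log^CN\log(1/\varepsilon))$.

In standard situations (A4) need not be assumed. Say that the *nontrapping bound* holds if, for every $f\in L^2(\Omega)$, the problem $a(u,v)=\int f\bar v$ on $V$ has a unique solution, and $\|u\|_{L^2}\le Ck\|f\|_{L^2}$. For $A=I$, $n=\beta=1$ and $V=H^1(\Omega)$, it holds on convex polygons [Me] and on all smooth domains [BSW].

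**Corollary 2.** *Assume (A1)–(A3) with $\alpha=1$, and let $k(kh)^{2p}$ be at most a sufficiently small constant. The cost is $O(N\log^CN\log(1/\varepsilon))$, uniformly in $k$, in each of the following cases.*

*(a) $\operatorname{Im}n\ge1/(C_0k)$.*

*(b) $\Omega$ is a convex polygon, $V=H^1(\Omega)$, $p=1$, $A=I$, $\beta=1$, and $n$ is a constant with $\operatorname{Re}n=1$. This is the model problem of [HL], including zero absorption.*

*(c) The nontrapping bound holds and the problem is piecewise smooth. That is, $\Sigma$ is a finite disjoint union of smooth closed hypersurfaces, $A$ is real, $A,n,\beta$ are independent of $k$ and smooth up to $\Sigma$ from each side, and the Dirichlet boundary is a union of components of $\partial\Omega$. The mesh fits $\Sigma$, so that the usual order-$p$ interpolation estimates hold on $V\cap H^{p+1}(\Omega\setminus\Sigma)$.*

In case (c) one can take $N\asymp k^{d+d/(2p)}$. For large $p$ the total cost is then $O(k^{d+\delta})$, for any prescribed $\delta>0$.

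Perfectly matched layers (PML) are not exactly passive. They are covered by the next statement.

**Corollary 3.** *Let $a$ satisfy (A1)–(A3). Let $a'$ be a form with a sparse matrix that satisfies (A4) and*

$$
|a'(u,v)-a(u,v)|\le C_0k^{-1}\|u\|_{1,k}\|v\|_{1,k}.
$$

*Then the conclusion of Theorem 1 holds for $a'$, with $\rho^2(E+\Theta k^d)$ in place of $E+\rho\Theta k^d$. The Cartesian PML form of [GGGLS, XYGGZ] is such a perturbation of a form satisfying (A1) and (A2).*

These are asymptotic complexity results for fixed $p$. The exponent $C_d$ is large and has not been optimized. I do not claim that the algorithm is competitive in practice as it stands.

### 1.3 Method and credits

The proof has three steps.

1. **An exact coarse problem (§4).** Coercive solves reduce the system to a nearly banded matrix on a lattice of $O(k^d)$ points. Away from $\Sigma$ this matrix is nearly translation invariant, whatever the mesh. Making the form coercive by adding a smoothing term is an idea from [GS1]. The decay argument is that of [MP].

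2. **Schwarz decomposition in Fourier space (§§3.1–3.2).** We split frequency space into small cubes and put an absorbing potential outside each cube. Each resulting problem carries waves in one direction only, so a single sweep solves it. This inverts a weakly shifted operator on any box far from $\Sigma$. The step draws on restricted additive Schwarz [CS], directional splitting [BL], sweeping [EY], exponential weights [CT] and shifted operators [GGS].

3. **A multirate iteration (§3.3).** Up to logarithms, a point at distance $\ell$ from $\Sigma$ receives the shift $1/\ell$ and is updated once every $\ell$ steps. An average step then costs about $k^{d-1}$, and $O(\rho k)$ steps halve the residual. Convergence follows from an energy inequality, so reflection and diffraction need no analysis. The step is related to conservative local time stepping [OS], time averaging [AGR], the treatment of boundaries in [ACDGGZ], and the scheduling of subroutines in [BJY].

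## 2. A theorem about lattice matrices

From now on $|\cdot|$ is the maximum norm on $\mathbb R^d$, and $Q(z,b)=\{x\in\mathbb Z^d:|x-z|\le b\}$. A matrix $Z$ has *range* $m$ if $Z(x,y)=0$ for $|x-y|>m$. We write $\operatorname{Re}Z=(Z+Z^*)/2$, and $Z_Y$ for the principal submatrix on $Y$. If $\operatorname{Re}Z\ge s>0$, then $\|Z_Y^{-1}\|\le1/s$ for every $Y$. Vectors are extended by zero when needed.

**Theorem 4.** *Let $\Lambda\subset\mathbb Z^d$ be finite, let $w\ge w_0(d)$ be an integer, and let $r:\Lambda\to[1,M]$ be 1-Lipschitz, where $M\le e^w$ and $|\Lambda|\le e^w$. Let $H$ be a matrix on $\ell^2(\Lambda)$ with the following properties.*

**(L1)** *$H$ has range $w$, $\|H\|\le w$, $\operatorname{Re}H\ge e^{-w}$ and $\|H^{-1}\|\le M$.*

**(L2)** *If $r(z)\ge w$, then $Q(z,r(z))\subset\Lambda$ and*

$$
|H(x+\mathbf e,y+\mathbf e)-H(x,y)|\le1/r(z)
$$

*for every coordinate vector $\mathbf e$, whenever all four points lie in $Q(z,r(z))$.*

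**(L3)** *If $r(z)\ge w$, the symbol $\widehat H_z(\xi)=\sum_yH(z+y,z)e^{-iy\cdot\xi}$ satisfies $|\widehat H_z|+|\nabla\operatorname{Im}\widehat H_z|\ge1/w$ everywhere.*

*Then there is a linear map $f\mapsto u$ with $\|Hu-f\|\le\frac12\|f\|$ that can be evaluated in*

$$
w^{O(1)}M\sum_{x\in\Lambda}\frac1{r(x)}
$$

*operations. The exponent depends only on $d$.*

## 3. Proof of Theorem 4

Put $P=w^{c_1}$, where $c_1$ is a sufficiently large integer depending only on $d$. In error terms such as $w^{O(1)}/P$, the exponent $O(1)$ will not depend on $c_1$. Such terms can therefore be made smaller than any required fixed power of $1/w$. Exponents in operation counts may depend on $c_1$.

A quantity is *negligible* if it is at most $\exp(Cw-w^2)$, with $C$ depending only on $d$. Every iteration below has a prescribed number of steps, so all the maps we construct are linear.

### 3.1 One sweep solves a one-way problem

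**Lemma 5.** *Let $Y$ be a lattice cube with $|Y|\le e^w$, and let $\mathbf e$ be a signed coordinate vector. Let $Z$ be a matrix on $Y$ of range $P$, with $\|Z\|\le P$ and $\operatorname{Re}Z\ge e^{-w}$. Suppose that $Z_s=e^{-s\,\mathbf e\cdot x}Ze^{s\,\mathbf e\cdot x}$ satisfies*

$$
\operatorname{Re}Z_s\ge \frac s{4w}\qquad(0<s\le1/P).\tag{1}
$$

*Then in $w^{O(1)}|Y|$ operations one can compute $u$ such that $\|Zu-f\|/\|f\|$ is negligible.*

*Proof.* For $X',X''\subset X\subset Y$, (1) gives

$$
\|1_{X'}Z_X^{-1}1_{X''}\|\le\frac{4w}s\exp\Big(s\big(\max_{X'}\mathbf e\cdot x-\min_{X''}\mathbf e\cdot x\big)\Big).\tag{2}
$$

Put $L=2w^2P$ and define

$$
Y_j=\{x\in Y:jL\le\mathbf e\cdot x<(j+1)L\},\qquad X_j=Y_{j-1}\cup Y_j,\qquad Y_{\le j}=\bigcup_{i\le j}Y_i.
$$

Taking $s=1/L$ in (2) gives $\|Z_{X_j}^{-1}\|\le4e^2wL$. Hence $w^{O(1)}$ steps of the iteration $v\leftarrow v+P^{-2}Z_{X_j}^*(g-Z_{X_j}v)$ solve $Z_{X_j}v=g$ with negligible relative error. This costs $w^{O(1)}|X_j|$.

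Start from zero and visit the nonempty slabs in increasing order. At step $j$, put $g_j=1_{Y_j}(f-Zu_{j-1})$, compute $v_j\approx Z_{X_j}^{-1}g_j$ as above, and set $u_j=u_{j-1}+v_j$. The total cost is $w^{O(1)}|Y|$, and $u_j$ is supported in $Y_{\le j}$.

We claim that $\|1_{Y_{\le j}}(Zv_j-g_j)\|$ is a negligible multiple of $\|g_j\|$. On $X_j$ this holds by construction. On $Y_{\le j-2}$, the vector $Zv_j$ involves only the values of $v_j$ with $\mathbf e\cdot x<(j-1)L+P$. By (2) with $s=1/P$ and $X''=Y_j$, the exact solution has norm at most $4wPe^{1-2w^2}\|g_j\|$ there. This proves the claim.

Let $\varrho_j=1_{Y_{\le j}}(f-Zu_j)$. Then

$$
\varrho_j=\varrho_{j-1}-1_{Y_{\le j}}(Zv_j-g_j).
$$

Suppose $\|\varrho_{j-1}\|\le\|f\|$. The equation $Z_{Y_{\le j-1}}u_{j-1}=1_{Y_{\le j-1}}f-\varrho_{j-1}$ gives $\|u_{j-1}\|\le2e^w\|f\|$, so $\|g_j\|\le(1+2Pe^w)\|f\|$. Thus $\|\varrho_j-\varrho_{j-1}\|/\|f\|$ is negligible. There are at most $e^w$ slabs, so the lemma follows by induction. ∎

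### 3.2 The local solver

Let $\ell(x)$ be the largest power of two not exceeding $\max\{1,r(x)/P^3\}$. Put $\sigma(x)=1/\ell(x)$, also viewed as a diagonal matrix. Since $r$ is 1-Lipschitz,

$$
\ell(x)/\ell(z)\in\{\tfrac12,1,2\}\qquad\text{if }|x-z|\le P^2\ell(z).\tag{3}
$$

**Lemma 6.** *Let $z\in\Lambda$, $\ell=\ell(z)$ and $Y=Q(z,P^2\ell)\cap\Lambda$. Given $f$ supported in $Q(z,\ell)\cap\Lambda$, one can compute in $w^{O(1)}\ell^d$ operations a vector $u$ supported in $Y$ with*

$$
\|(H+\sigma)u-f\|\le e^{-w^2}\|f\|.
$$

*Proof.* Suppose first that $\ell\le w^2$. Then $\sigma\ge1/(2w^2)$ on $Y$, and $\|H+\sigma\|\le2w$. While the residual is supported in $Y$, Richardson iteration with step $1/(8w^4)$ multiplies its squared norm by at most $1-1/(16w^6)$. So $32w^8$ steps suffice. Supports grow by $w$ per step and remain in $Y$.

Now let $\ell>w^2$. Then $r(z)\ge P^3\ell$, and $Y$ is a full cube.

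For a trigonometric polynomial $g=\sum g_ye^{-iy\cdot\xi}$, let $\operatorname{Op}(g)$ be the convolution matrix $(g_{x-y})$. Its norm is $\sup|g|$ and its real part is $\operatorname{Op}(\operatorname{Re}g)$.

Write $\widehat H=\widehat H_z$. By (L1), $\widehat H$ and its first derivatives have Lipschitz constant at most $w^{d+4}$. Telescoping (L2) along a lattice path from $z$ to $y\in Y$ gives

$$
|H(x,y)-\operatorname{Op}(\widehat H)(x,y)|\le d/P\qquad(y\in Y).\tag{4}
$$

*Step 1: frequency cutoffs.* Put $\delta=2\pi w^{-d-7}$ and $m=w^{2d+16}$. Partition the torus $(\mathbb R/2\pi\mathbb Z)^d$ into $w^{O(1)}$ cubes $I_\nu$ of side $\delta$, with centres $\xi_\nu$.

Let $\Phi$ be the probability density proportional to $\prod_i\cos^{2m}(\xi_i/2)$. The mean of $\cos^{2m}$ is at least $1/(2m+1)$, and $\cos t\le e^{-t^2/2}$ for $|t|\le\pi/2$. So the mass of $\Phi$ outside $\{|\xi|\le\delta\}$ is at most $d(2m+1)e^{-m\delta^2/4}\le e^{-w^2}$. Define

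$$
\psi_\nu=\Phi*1_{I_\nu},\qquad\gamma_\nu=\Phi*1_{\{|\xi-\xi_\nu|>3\delta\}} .
$$

These are explicit trigonometric polynomials of degree $m$ in each variable, with values in $[0,1]$. They satisfy

$$
\sum_\nu\psi_\nu=1,\qquad\psi_\nu\gamma_\nu\le e^{-w^2}.
$$

Moreover $\psi_\nu\le e^{-w^2}$ where $|\xi-\xi_\nu|\ge2\delta$, and $\gamma_\nu\ge\frac12$ where $|\xi-\xi_\nu|>4\delta$.

Call $\nu$ *elliptic* if $|\widehat H(\xi_\nu)|\ge1/(2w)$, and *propagating* otherwise.

*Step 2: propagating pieces are one-way.* Let $\nu$ be propagating. By (L3) and the choice of $\delta$, there is a signed coordinate vector $\mathbf e$ with

$$
\mathbf e\cdot\nabla\operatorname{Im}\widehat H\ge\frac1{3w}\qquad\text{on }\{|\xi-\xi_\nu|\le4\delta\}.
$$

Outside this set $\gamma_\nu\ge\frac12$. Therefore, on the whole torus,

$$
\gamma_\nu+s\,\mathbf e\cdot\nabla\operatorname{Im}\widehat H\ge \frac s{3w}\qquad(0<s\le1/P).\tag{5}
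$$

Put $\sigma_0=2/\ell$ and $Z=Z^\nu=(H+\sigma_0+\operatorname{Op}(\gamma_\nu))_Y$. Expanding the entries $Z(x,y)e^{-s\,\mathbf e\cdot(x-y)}$ of $Z_s$ gives

$$
\|Z_s-Z-sZ'\|\le w^{O(1)}s^2,\qquad Z'(x,y)=-\mathbf e\cdot(x-y)\,Z(x,y).
$$

By (4), $Z'$ differs in norm by at most $w^{O(1)}/P$ from $\operatorname{Op}(-i\,\mathbf e\cdot\nabla(\widehat H+\gamma_\nu))_Y$. The real part of this symbol is $\mathbf e\cdot\nabla\operatorname{Im}\widehat H$. Using $\operatorname{Re}H\ge0$ and (5), we obtain

$$
\operatorname{Re}Z_s\ge\operatorname{Op}\big(\gamma_\nu+s\,\mathbf e\cdot\nabla\operatorname{Im}\widehat H\big)_Y-\frac{w^{O(1)}s}P\ge\frac s{4w}.
$$

So Lemma 5 applies to $Z^\nu$. Also $\|(Z^\nu)^{-1}\|\le1/\sigma_0=\ell/2$.

*Step 3: one Schwarz step.* Let $g$ be supported in $Q(z,b)$, where $b\le P^2\ell/2$. Choose a cutoff $0\le\chi\le1$ that equals 1 on $Q(z,b+m)$, vanishes outside $Q(z,b+m+P\ell)$, and has Lipschitz constant $1/(P\ell)$. Put $\Psi_\nu=\chi\operatorname{Op}(\psi_\nu)$. Then $\Psi_\nu g=\operatorname{Op}(\psi_\nu)g$ and $\sum_\nu\Psi_\nu g=g$.

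For elliptic $\nu$, set $v_\nu=g/\widehat H(\xi_\nu)$. For propagating $\nu$, compute $v_\nu\approx(Z^\nu)^{-1}g$ by Lemma 5; then $\|v_\nu\|\le\ell\|g\|$. We claim that $v=\sum_\nu\Psi_\nu v_\nu$ satisfies

$$
\|(H+\sigma_0)v-g\|\le\tfrac1{10}\|g\|.\tag{6}
$$

Let $\nu$ be propagating. All nonzero columns of $\Psi_\nu$ are indexed by points of $Y$, so

$$
(H+\sigma_0)\Psi_\nu v_\nu-\Psi_\nu g=\Psi_\nu(Z^\nu v_\nu-g)-\chi\operatorname{Op}(\psi_\nu\gamma_\nu)v_\nu+[H,\Psi_\nu]v_\nu .
$$

The first two terms are negligible multiples of $\|g\|$. For the third, write

$$
[H,\Psi_\nu]=[H,\chi]\operatorname{Op}(\psi_\nu)+\chi[H,\operatorname{Op}(\psi_\nu)].
$$

The entries of $[H,\chi]$ are at most $w^2/(P\ell)$. By (L2), the commutator of $H$ with a translation of length at most $m$ has entries at most $dm/r(z)$ in the columns indexed by $Y$. All ranges involved are $w^{O(1)}$. Hence

$$
\|[H,\Psi_\nu]v_\nu\|\le \frac{w^{O(1)}}{P\ell}\|v_\nu\|\le \frac{w^{O(1)}}P\|g\|.
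$$

The sum of the errors over all propagating $\nu$ is therefore at most $\|g\|/20$.

Let $v_{\rm el}=\sum_{\nu\text{ elliptic}}\Psi_\nu v_\nu$. Since the $\psi_\nu$ form a nonnegative partition of unity, $\|v_{\rm el}\|\le2w\|g\|$. By (4) and $\ell>w^2$,

$$
\|(H+\sigma_0-\operatorname{Op}(\widehat H))v_{\rm el}\|\le\big(w^{O(1)}/P+4/w\big)\|g\|.
$$

Finally, $\operatorname{Op}(\widehat H)v_{\rm el}-\sum_{\nu\text{ elliptic}}\Psi_\nu g$ is obtained from $g$ by the multiplier

$$
\sum_{\nu\text{ elliptic}}\psi_\nu\big(\widehat H/\widehat H(\xi_\nu)-1\big).
$$

Its modulus is at most $4\delta w^{d+5}=8\pi/w^2$, plus a negligible term. This proves (6).

*Step 4: iteration.* By (6) and $\operatorname{Re}H\ge0$, we have $\sigma_0\|v\|\le1.1\|g\|$. By (3), $|\sigma-\sigma_0|\le\frac34\sigma_0$ on $Y$. Hence

$$
\|(H+\sigma)v-g\|\le0.925\,\|g\|.
$$

The new residual is supported in $Q(z,b+2P\ell)$. Start from $g=f$ and repeat on the residual $14w^2$ times. This gives the required accuracy, and $b\le\ell+28w^2P\ell\le P^2\ell/2$ throughout. The cost is $w^{O(1)}|Y|=w^{O(1)}\ell^d$. ∎

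### 3.3 The multirate iteration

Let $\Lambda_j=\{x:\ell(x)=2^j\}$. Split $\Lambda_j$ into *tiles* by intersecting it with the dyadic cubes of side $2^j$. Apply Lemma 6 to the restriction of a vector to each tile, with $z$ a fixed point of that tile, and add the results. This defines a matrix $R$ with

$$
\|(H+\sigma)R-I\|\le|\Lambda|^{1/2}e^{-w^2}.
$$

Thus $R$ is invertible, and $H':=R^{-1}-\sigma$ differs from $H$ by a matrix of negligible norm. By (L1),

$$
R=(H'+\sigma)^{-1},\qquad\operatorname{Re}H'\ge0,\qquad\|H'^{-1}\|\le2M .\tag{7}
$$

So we may treat $R$ as an exact resolvent. The matrix $H'$ is never computed.

By (3), $R$ maps vectors supported in $\Lambda_j$ to vectors supported in $\Lambda_{j-1}\cup\Lambda_j\cup\Lambda_{j+1}$. By (3) and (L2), the dyadic cube containing a tile of $\Lambda_j$ also lies in this union. Consequently

$$
\text{applying }R1_{\Lambda_j}\text{ costs at most }w^{O(1)}\big(|\Lambda_{j-1}|+|\Lambda_j|+|\Lambda_{j+1}|\big).\tag{8}
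$$

Put $F(u)=R(f+\sigma u)$. Its fixed point is $u_*=H'^{-1}f$. Let $t_*$ be the power of two in $[16M,32M)$; every $\ell(x)$ divides it.

Define $u_0=0$ and $u_1,\dots,u_{t_*}$ by

$$
u_t(x)=\begin{cases}\displaystyle\frac1{\ell(x)}\sum_{s=t-\ell(x)}^{t-1}F(u_s)(x)&\text{if }\ell(x)\text{ divides }t,\\[2mm] u_{t-1}(x)&\text{otherwise.}\end{cases}\tag{9}
$$

The output is $u=F(u_{\rm av})$, where $u_{\rm av}=t_*^{-1}\sum_{s<t_*}u_s$.

**Lemma 7.** $\|H'u-f\|\le2\|u_*\|/t_*$.

*Proof.* Write $\|v\|_\sigma^2=\sum_x\sigma(x)|v(x)|^2$. If $v=R\sigma g$, then (7) gives

$$
\|v\|_\sigma^2\le\operatorname{Re}((H'+\sigma)v,v)=\operatorname{Re}(\sigma g,v)\le\|g\|_\sigma\|v\|_\sigma .
$$

So $R\sigma$ is nonexpansive in this norm.

Put $e_t=u_t-u_*$, so that $F(u_t)-u_*=R\sigma e_t$. Let $t$ be a multiple of $\ell(x)$. The value $e_s(x)$ is constant for $t\le s<t+\ell(x)$. By (9) and Jensen's inequality,

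$$
|e_{t+\ell(x)}(x)|^2-|e_t(x)|^2\le\sum_{s=t}^{t+\ell(x)-1}\sigma(x)\Big(|(R\sigma e_s)(x)|^2-|e_s(x)|^2\Big).
$$

Summing over these intervals and over $x$ gives

$$
\|e_{t_*}\|^2-\|e_0\|^2\le\sum_{s<t_*}\big(\|R\sigma e_s\|_\sigma^2-\|e_s\|_\sigma^2\big)\le0 .
$$

Hence $\|u_{t_*}\|\le2\|u_*\|$.

Summing the increments in (9) gives

$$
u_{t_*}=\sigma\sum_{s<t_*}(F(u_s)-u_s)=t_*\sigma(u-u_{\rm av}).
$$

Since $(H'+\sigma)u=f+\sigma u_{\rm av}$, we conclude that $H'u-f=-u_{t_*}/t_*$. ∎

By (7) and Lemma 7, $\|H'u-f\|\le\frac14\|f\|$ and $\|u\|\le3M\|f\|$. Since $\|H-H'\|$ is negligible, $\|Hu-f\|\le\frac12\|f\|$.

It remains to count operations. Since $F$ is affine, the update (9) on $\Lambda_j$ is the restriction of $F$ applied to the mean of the last $2^j$ iterates. That mean is needed only on $\Lambda_{j-1}\cup\Lambda_j\cup\Lambda_{j+1}$. During these $2^j$ steps the iterate is constant on $\Lambda_j$ and $\Lambda_{j+1}$, and takes at most two values on $\Lambda_{j-1}$.

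By (8), one update of $\Lambda_j$ therefore costs $w^{O(1)}\sum_{|i-j|\le2}|\Lambda_i|$. Each nonempty level $\Lambda_j$ is updated $t_*/2^j$ times, and $u_{\rm av}$ is accumulated during these updates. The total cost is

$$
w^{O(1)}t_*\sum_j2^{-j}|\Lambda_j|\le w^{O(1)}M\sum_x\frac1{r(x)},
$$

because $\ell\ge r/(2P^3)$. This proves Theorem 4. ∎

## 4. Proof of Theorem 1

Constants $C,c>0$ now depend on $\Omega$ and the fixed constants. For bounded $k$, the system has bounded condition number in the energy norm, and preconditioned Richardson iteration on the normal equations proves the theorem. We therefore assume that $k$ is large.

### 4.1 An exact coarse problem

Let $\omega>0$ be a small constant, fixed below. Put $K=k/\omega$ and dilate $\Omega$ to $D=K\Omega$. We keep the names of the dilated objects. After multiplication by $\omega^2K^d$, the form becomes

$$
a(u,v)=\int_D\big(A\nabla u\cdot\nabla\bar v-\omega^2nu\bar v\big)-i\omega\int_{\partial D}\beta u\bar v .
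$$

It is bounded on $H^1(D)$ uniformly in $K$, by the scaled trace inequality. The mesh size is now $\mathfrak h=Kh\le C$. We give $V_h$ the $H^1(D)$ norm. By (A4), the operator $\mathcal A$ of $a$, from $V_h$ to its antidual, satisfies $\|\mathcal A^{-1}\|\le C\rho K$.

Let $\phi$ be the centred tensor-product cardinal B-spline of degree $p$, so that

$$
\hat\phi(\xi)=\prod_i\Big(\frac{\sin(\xi_i/2)}{\xi_i/2}\Big)^{p+1}.
$$

It is even, nonnegative, compactly supported and in $H^p$. With $\phi_z=\phi(\cdot-z)$, we have $\int\phi=1$ and $\sum_{z\in\mathbb Z^d}\phi_z=1$. Define

$$
\Lambda=\{z\in\mathbb Z^d:\operatorname{supp}\phi_z\cap D\neq\emptyset\},\qquad(Sv)(z)=\int_Dv\phi_z .
$$

Then $|\Lambda|\le CK^d$ and $\|S\|_{L^2\to\ell^2}\le1$.

For large $K$, and also with $\mathbb R^d$ in place of $D$,

$$
\|v\|_{L^2(D)}^2\le C_\Omega\big(\|\nabla v\|^2_{L^2(D)}+\|Sv\|^2\big),\tag{10}
$$

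where $C_\Omega$ depends only on $\Omega$ and $p$. To see this, extend $v$ minus its mean by a Sobolev extension operator on $\Omega$, and add the mean back. The extension $\tilde v$ satisfies the dilation-invariant bound $\|\nabla\tilde v\|_{L^2(\mathbb R^d)}\le C\|\nabla v\|_{L^2(D)}$. By the interior cone condition, $D$ is covered by cubes $Q_z\supset\operatorname{supp}\phi_z$ of a fixed size, centred at the lattice points with $\operatorname{supp}\phi_z\subset D$. Poincaré's inequality gives

$$
\|\tilde v\|_{L^2(Q_z)}^2\le C\big(\|\nabla\tilde v\|^2_{L^2(Q_z)}+|Sv(z)|^2\big).
$$

Summing over these $z$ proves (10).

Define $b(u,v)=a(u,v)+(Su,Sv)$. By (A1),

$$
\operatorname{Re}\big(e^{i\theta}b(v,v)\big)\ge C_0^{-1}\|\nabla v\|^2+\cos\theta\,\|Sv\|^2-C_0\omega^2\|v\|^2 .
$$

Using (10), fix $\omega<1/C_0$ so small that the right side is at least $c\|v\|_{H^1}^2$, both on $D$ and on $\mathbb R^d$.

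The operator $\mathcal B=\mathcal A+S^*S$ is thus uniformly bounded and coercive. Preconditioned Richardson iteration applies $\mathcal B^{-1}$ to relative accuracy $\eta$ in $O((E+K^d)\log(1/\eta))$ operations.

Our coarse matrix is

$$
T=I-S\mathcal B^{-1}S^*\qquad\text{on }\ell^2(\Lambda).
$$

Direct multiplication gives

$$
T^{-1}=I+S\mathcal A^{-1}S^*,\qquad\mathcal A\mathcal B^{-1}(f+S^*\lambda)-f=S^*(T\lambda-S\mathcal B^{-1}f).\tag{11}
$$

If $U=\mathcal B^{-1}S^*\lambda$, then $(T\lambda,\lambda)=\|\lambda\|^2-\overline{b(U,U)}$. The imaginary part of this is $\operatorname{Im}a(U,U)\le0$. Hence

$$
\|T\|\le C,\qquad\|T^{-1}\|\le C\rho K,\qquad\operatorname{Re}(iT)\ge0 .\tag{12}
$$

### 4.2 Structure of the coarse matrix

Let $U_y\in V_h$ solve $b(U_y,v)=\int_D\phi_y\bar v$ for all $v\in V_h$. Then $T(x,y)=\delta_{xy}-\int_D\phi_xU_y$.

For constants $(A_0,n_0)$ satisfying (A1), let $b_0$ be the corresponding form on $H^1(\mathbb R^d)$, including the term $(Su,Sv)$. Define $U^0\in H^1(\mathbb R^d)$ and the kernel $t$ by

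$$
b_0(U^0,v)=\int\phi\bar v\quad(v\in H^1(\mathbb R^d)),\qquad t(x)=\delta_{x0}-\int\phi_xU^0.
$$

Then

$$
-\nabla\cdot A_0\nabla U^0-\omega^2n_0U^0=\sum_xt(x)\phi_x .\tag{13}
$$

By coercivity, $U^0\in H^1$ and $t\in\ell^2$ are uniformly bounded and are Lipschitz functions of $(A_0,n_0)$. The right side of (13) is bounded in $H^p$, so elliptic regularity on $\mathbb R^d$ gives $\|U^0\|_{H^{p+1}}\le C$.

**Lemma 8 (decay).** *For $s\ge0$,*

$$
\|U_y\|_{H^1(D\cap\{|x-y|>s\})}+\|U^0\|_{H^1(\{|x|>s\})}\le Ce^{-cs}.
$$

*In particular $|T(x,y)|+|t(x-y)|\le Ce^{-c|x-y|}$.*

*Proof.* Let $J(s)$ be the square of the first norm. Let $\eta$ be a 1-Lipschitz cutoff that is 0 for $|x-y|\le s$ and 1 for $|x-y|\ge s+1$. Put $v=I_h(\eta U_y)$, where $I_h$ is nodal interpolation.

On an element $\tau$ containing a point $x_\tau$,

$$
v=\eta(x_\tau)U_y+I_h\big((\eta-\eta(x_\tau))U_y\big).
$$

Since $|\eta-\eta(x_\tau)|\le\operatorname{diam}\tau\le C$ there, the inverse inequality gives $\|v\|_{H^1(\tau)}\le C\|U_y\|_{H^1(\tau)}$.

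We have $v=0$ for $|x-y|<s-C$ and $v=U_y$ for $|x-y|>s+C$. For $s$ larger than a constant, $b(U_y,v)=0$. The form $b$ couples only points at bounded distance. So, for a constant $C'$,

$$
cJ(s+C')\le|b(v,v)|=|b(v-U_y,v)|\le C\big(J(s-C')-J(s+C')\big).
$$

Thus $J(s+C')\le\frac C{C+c}J(s-C')$, and iteration gives the claim. For $U^0$, use the same argument with $v=\eta U^0$. ∎

**Lemma 9 (nonzero group velocity).** *The symbol $\hat t(\xi)=\sum_xt(x)e^{-ix\cdot\xi}$ satisfies $|\hat t|+|\nabla\operatorname{Re}\hat t|\ge c$, uniformly in $\xi$ and $(A_0,n_0)$.*

*Proof.* The admissible pairs $(A_0,n_0)$ form a compact set. By Lemma 8, $\hat t$ depends on them continuously in $C^1$. It therefore suffices to show that $\nabla\operatorname{Re}\hat t(\xi)\ne0$ whenever $\xi\in[-\pi,\pi]^d$ and $\hat t(\xi)=0$.

By Lemma 8, $\widehat{U^0}$ is smooth and bounded. Put $\Pi(\xi)=A_0\xi\cdot\xi-\omega^2n_0$. Equation (13) and Poisson summation give

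$$
\Pi\,\widehat{U^0}=\hat\phi\,\hat t,\qquad1-\hat t(\xi)=\sum_{j\in\mathbb Z^d}(\widehat{U^0}\hat\phi)(\xi+2\pi j).\tag{14}
$$

The series converges uniformly because $p+1\ge2$.

Suppose $\hat t(\xi)=0$. For $j\neq0$ we have $|\xi+2\pi j|\ge\pi$, so $\Pi(\xi+2\pi j)\ne0$ because $\omega<1/C_0$. Since $\hat t$ is periodic, the first identity gives $\widehat{U^0}(\xi+2\pi j)=0$. The second then gives $\widehat{U^0}(\xi)\hat\phi(\xi)=1$, and the first gives $\Pi(\xi)=0$.

It follows that $\xi\ne0$ and $(\operatorname{Im}A_0)\xi\cdot\xi=\omega^2\operatorname{Im}n_0\ge0$. Since $\operatorname{Im}A_0\le0$, we get $(\operatorname{Im}A_0)\xi=0$. Differentiating the first identity in (14) now yields

$$
\nabla\hat t(\xi)=2A_0\xi/\hat\phi(\xi)^2,
$$

which is real and nonzero. ∎

Write $t_y$ for the kernel $t$ with $(A_0,n_0)=(A(y),n(y))$.

**Lemma 10 (consistency).** *Let $C\le w\le K$ and let $y\in\Lambda\cap D$ satisfy $\operatorname{dist}(y,\Sigma)\ge5w$. For $|x-y|\le w$,*

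$$
|T(x,y)-t_y(x-y)|\le C\big((w/K)^\alpha+\mathfrak h^{2p}+e^{-cw}\big).
$$

*Proof.* Freeze the coefficients at $y$. On the cube of radius $4w$ about $y$, all elements are straight, and the coefficients differ from the frozen ones by at most $C(w/K)^\alpha$.

Let $\zeta$ be a smooth cutoff with uniformly bounded derivatives, equal to 1 within distance $2w$ of $y$ and to 0 beyond distance $3w$. For $z\in\{x,y\}$ put $U_z^0=U^0(\cdot-z)$ and $v_z=I_h(\zeta U_z^0)\in V_h$. By interpolation and Lemma 8,

$$
\|U_z^0-v_z\|_{H^1(\mathbb R^d)}\le C(\mathfrak h^p+e^{-cw}).
$$

Let $\zeta'$ be a 1-Lipschitz cutoff equal to 1 within distance $4w-1$ of $y$ and to 0 beyond distance $4w$. For $v\in V_h$,

$$
b(U_z-v_z,v)=b_0(U_z^0-v_z,\zeta'v)+(b_0-b)(v_z,\zeta'v).
$$

Coercivity therefore gives

$$
\|U_z-v_z\|_{H^1(D)}\le C\big(\mathfrak h^p+e^{-cw}+(w/K)^\alpha\big).
$$

The bilinear form $\mathfrak b(u,v)=b(u,\bar v)$ is symmetric, and $\mathfrak b(U_z,v)=\int\phi_zv$ for $v\in V_h$. Hence

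$$
\int\phi_xU_y=\int\phi_xv_y+\int\phi_yv_x-\mathfrak b(v_x,v_y)+\mathfrak b(U_x-v_x,U_y-v_y).
$$

The same identity holds with $U_z^0$ and the bilinear form $\mathfrak b_0$ of $b_0$. Subtract the two. The integrals containing $v_x$ and $v_y$ cancel, and $|(\mathfrak b-\mathfrak b_0)(v_x,v_y)|\le C(w/K)^\alpha$. The remaining terms are quadratic in the errors just estimated. ∎

### 4.3 Assembly and solution

Put $\kappa=K^{-q-2}$ and $w=\lceil C_1\log K\rceil$, where $C_1$ is a sufficiently large constant.

**Assembly.** For each of the $(2w+1)^d$ residue classes of $\Lambda$ modulo $2w+1$, apply $T$ to the indicator vector of the class, with error at most $e^{-w}$. This costs $w^{O(1)}(E+K^d)$ in total.

For $|x-y|\le w$, let $T'(x,y)$ be the $x$-entry of the vector computed for the class of $y$. Set all other entries of $T'$ to zero. Every other member of the class of $y$ is at distance more than $w$ from $x$. So Lemma 8 gives

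$$
\|T'-T\|\le C|\Lambda|e^{-cw}\le\kappa.
$$

Put $H=iT'+2\kappa I$. Then $\|H-iT\|\le3\kappa$. By (12), $\operatorname{Re}H\ge\kappa\ge e^{-w}$, and (L1) holds with $M=C\rho K$. For large $C_1$ we also have $M,|\Lambda|\le e^w$.

**The regularity radius.** Let $\mu=K^{-\alpha}+\mathfrak h^{2p}$, so that $K^{-1}\le\mu\le C\Theta/K$. Define

$$
r(z)=\max\Big\{1,\ \min\Big\{\frac{\operatorname{dist}(z,\Sigma)}{10},\ \frac1{w^{d+3}\mu}\Big\}\Big\}.
$$

This function is 1-Lipschitz and at most $M$.

Suppose $r(z)\ge w$. Points of $\Lambda\setminus D$ lie within bounded distance of $\partial D$, so $z\in D$. Every $y\in Q(z,r(z))$ then lies in $D$, at distance at least $9w$ from $\Sigma$. Lemma 10 gives

$$
|H(x,y)-it_y(x-y)|\le Cw\mu\qquad(|x-y|\le w).\tag{15}
$$

For neighbouring points of this cube, $\|t_{y+\mathbf e}-t_y\|_{\ell^2}\le CK^{-\alpha}$. Since $\mu\le w^{-d-3}/r(z)$, (L2) follows.

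By (15) and Lemma 8,

$$
\|\widehat H_z-i\hat t_z\|_{C^1}\le Cw^{d+2}\mu+Ce^{-cw}\le C/w^2.
$$

So Lemma 9 gives (L3).

By (A2), for $s\ge1$ at most $CK^{d-1}s$ points of $\Lambda$ lie within distance $s$ of $\Sigma$. Summing over dyadic $s\le CK$ gives

$$
M\sum_{z\in\Lambda}\frac1{r(z)}\le C\rho K\big(K^{d-1}\log K+K^dw^{d+3}\mu\big)\le Cw^{d+3}\rho\,\Theta K^d .\tag{16}
$$

**Solution.** Given $f$, put $g=S\mathcal B^{-1}f$. Apply Theorem 4 to successive residuals $O(w)$ times, to obtain $\lambda$ with $\|H\lambda-ig\|\le\kappa\|g\|$. Then $\|\lambda\|\le2M\|g\|$, and

$$
\|T\lambda-g\|\le(\kappa+6\kappa M)\|g\|\le C\|f\|/K.
$$

By (11), $u=\mathcal B^{-1}(f+S^*\lambda)$ satisfies $\|\mathcal Au-f\|\le C\|f\|/K$. The same bound holds if both applications of $\mathcal B^{-1}$ are made with relative accuracy $\kappa$, because $\kappa M\le C/K$. By (16), this whole pass costs $Cw^{O(1)}(E+\rho\Theta K^d)$.

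Now repeat the pass on the residual. After $j$ passes the error is at most $C\rho K(C/K)^j\|u_h\|_{H^1(D)}$. Since $\rho\le CK^q$, it suffices to take $j=O(\log(1/\varepsilon))$. Undoing the dilation proves Theorem 1. ∎

## 5. Proofs of the corollaries

**Proof of Corollary 2.** We have $\Theta\lesssim1$, so it suffices to verify (A4) with $\rho=O(1)$.

In case (a), $-\operatorname{Im}a(v,v)\ge(C_0k)^{-1}\|v\|^2$. Also

$$
\operatorname{Re}(e^{i\theta}a(v,v))\ge C_0^{-1}k^{-2}\|\nabla v\|^2-C_0\|v\|^2.
$$

Together these give $\|v\|_{1,k}^2\le Ck|a(v,v)|$.

In cases (b) and (c), discrete stability results of this kind are known [Wu, DW, GS1]. Here is a short proof in our notation.

The nontrapping bound holds in case (b) by [Me]. Indeed, $(\operatorname{Im}n)\|u\|\le\|f\|$, so the absorption term can be moved to the right side.

Let $T_\infty$ be defined like $T$, with $V$ in place of $V_h$. By (11) and the nontrapping bound, $\|T_\infty^{-1}\|\le CK$. Let $U\in V$ solve $b(U,\cdot)=S^*\lambda$, and let $U_h\in V_h$ be its Galerkin approximation. Define $U',U_h'$ in the same way from $\lambda'$. Symmetry and Galerkin orthogonality give

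$$
\sum_z\lambda'(z)\,((T-T_\infty)\lambda)(z)=\mathfrak b(U'-U_h',U-U_h).\tag{17}
$$

In the original variables, $U$ solves $-k^{-2}\nabla\cdot A\nabla U-nU=g$, where $g$ is a spline with coefficients proportional to $\lambda-SU$. Its conormal derivative is $ik\beta U$ off the Dirichlet boundary. Normalize $\|\lambda\|=K^{d/2}$. Then $\|U\|_{1,k}\le C$ and $\|g\|_{H^j}\le Ck^j$ for $j\le p$.

The elliptic shift theorem gives, with norms on $\Omega\setminus\Sigma$,

$$
\|U\|_{H^{j+2}}\le C\big(\|\nabla\cdot A\nabla U\|_{H^j}+k\|U\|_{H^{j+1}}\big)\qquad(0\le j\le p-1).
$$

See [Gr, Ch. 4] for case (b) and [Mc, Ch. 4] for case (c). By induction, $\|U\|_{H^{p+1}}\le Ck^{p+1}$. Céa's lemma for the coercive form $b$ then gives $\|U-U_h\|_{1,k}\le C(kh)^p$.

By (17), $\|T-T_\infty\|\le C(kh)^{2p}$. If $k(kh)^{2p}$ is small, it follows that $\|T^{-1}\|\le CK$. The second identity in (11) now shows that

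$$
\mathcal A^{-1}=\mathcal B^{-1}+\mathcal B^{-1}S^*T^{-1}S\mathcal B^{-1},
$$

which has norm at most $CK$. This argument covers all $k\ge2$, since decreasing $\omega$ makes $K$ large enough for (10). ∎

**Proof of Corollary 3.** Let $\mathcal A'$ be the matrix of $a'$, and let $\mathcal A_*$ be the matrix of $a$ with $n$ replaced by $n+i/k$. By the estimate in case (a) above, Theorem 1 applies to $\mathcal A_*$ with $\rho=O(1)$.

Since $\|\mathcal A'-\mathcal A_*\|\le C/k$, the operator $X=\mathcal A_*^{-1}\mathcal A'$ on $V_h$ satisfies $\|X\|\le C$ and $\|X^{-1}\|\le C\rho$. Let $X^\dagger=G^{-1}X^{\mathsf H}G$ be its adjoint in the energy inner product. For a small constant $\tau$, the iteration

$$
u\leftarrow u+\tau X^\dagger\mathcal A_*^{-1}(f-\mathcal A'u)
$$

contracts the error by the factor $1-c\rho^{-2}$.

The matrix $\mathcal A_*$ is complex symmetric, so each step needs two solves with $\mathcal A_*$ and one with $G$. Performing them with relative accuracy a small multiple of $k^{-2q-2}$ preserves the contraction, with $c/2$ in place of $c$. Thus $O(\rho^2\log(1/\varepsilon))$ steps suffice.

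Finally, the Cartesian PML operator is $-k^{-2}\sum_j(s_j^{-1}\partial_j)^2-n$, where $s_j=1+ig_j'(x_j)$ and the $g_j'\ge0$ are smooth and independent of $k$. We have

$$
(s_j^{-1}\partial_j)^2=\partial_js_j^{-2}\partial_j+s_j^{-3}s_j'\partial_j.
$$

The matrix $A=\operatorname{diag}(s_j^{-2})$ satisfies (A1) with $\theta=\arctan\max_j\|g_j'\|_\infty$. The first-order terms define a form of norm $O(1/k)$. ∎
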